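\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\title[The Dirac operator and torsion growth]{The Dirac operator and torsion growth \\ on arithmetic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every non-compact arithmetic locally symmetric space, of any rank, has a finite cover with a spin structure whose Dirac operator has discrete spectrum. We characterise these spin structures and prove Weyl's law for them. For hyperbolic manifolds this answers two questions of Martelli and Reid.

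The construction rests on a double cover that is non-trivial on every cusp. Twisting by it, we extend the torsion growth theorem of Bergeron and Venkatesh to non-uniform lattices of any $\Q$-rank. We deduce for instance that the torsion in the cohomology of the principal congruence subgroup of $\SL_3(\Z)$ of level $8m$, with $m$ odd and coefficients in $\Z^3$, grows exponentially with the index.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected semisimple $\Q$-group, with symmetric space $X$ of dimension $n$. By an \emph{arithmetic manifold} we mean a quotient $M=\Gamma\backslash X$, where $\Gamma<G(\Q)\cap G(\R)^0$ is a neat arithmetic group. Every arithmetic locally symmetric space of non-compact type is finitely covered by one of these, and $G$ may be taken simply connected.

The unipotent radical $U$ of a proper parabolic $\Q$-subgroup gives a compact manifold $(\Gamma\cap U)\backslash U(\R)$ immersed in $M$, which we call a \emph{cusp nilmanifold}. The action of $U(\R)$ frames $TM$ along it. A spin structure on $M$ is \emph{Lie} on this nilmanifold if the framing lifts to it, and \emph{non-Lie} otherwise. When $X=\mathbb H^n$ the cusp nilmanifolds are the cusp tori, and the non-Lie structures are the bounding ones. In that case B\"ar \cite{B} proved:

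\begin{thm}[B\"ar]
On a finite-volume hyperbolic spin manifold with torus cusps, the Dirac operator has spectrum $\R$ if some cusp is Lie, and has discrete spectrum otherwise.
\end{thm}

Martelli and Reid \cite{MR} realised the first alternative in all dimensions. They realised the second for $n\leq 8$, using right-angled polytopes. They asked whether it occurs for $n\geq 9$, and equivalently whether some cusped hyperbolic $n$-manifold has a spinnable Dehn filling. We treat this problem for all arithmetic locally symmetric spaces. The first step is to extend the dichotomy.

\begin{thm}\label{dichotomy}
Let $M$ be a non-compact arithmetic manifold with a spin structure, and let $D$ be its Dirac operator.
\begin{enumerate}
\item If some cusp nilmanifold is Lie, the spectrum of $D$ contains $(-\infty,-a]\cup[a,\infty)$ for some $a\geq0$.
\item If all cusp nilmanifolds are non-Lie, the spectrum of $D$ is discrete. The number of eigenvalues in $[-\lambda,\lambda]$ is asymptotic to $2^{\lfloor n/2\rfloor}(2\pi)^{-n}\omega_n\vol(M)\lambda^n$, where $\omega_n$ is the volume of the Euclidean unit ball.
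\end{enumerate}
\end{thm}

For hyperbolic manifolds this Weyl law is due to Moroianu \cite{Mor}; compare also Donnelly's bound for cusp forms \cite{Don}. We then show that both alternatives always occur.

\begin{thm}\label{existence}
Every non-compact arithmetic manifold has a finite cover carrying two spin structures, one Lie on all cusp nilmanifolds and the other non-Lie on all of them.
\end{thm}

\begin{cor}\label{dirac}
Every non-compact arithmetic locally symmetric space has a finite cover with a spin structure whose Dirac spectrum is discrete. In particular, in every dimension, each cusped arithmetic hyperbolic manifold has a finite cover with torus cusps that has a spin structure bounding on all cusps, and hence a spinnable Dehn filling.
\end{cor}

By the arithmeticity theorems, the only irreducible spaces of finite volume left out are the non-arithmetic real and complex hyperbolic ones. The existence of a spin cover is part of the statement. For real hyperbolic manifolds it is due to Sullivan \cite{Su}, see also \cite{LR}.

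The two spin structures differ by a character $\chi\colon\Gamma\to\{\pm1\}$ that is non-trivial on every cusp nilmanifold. We call such a character \emph{cuspidal}. Twisting by $\chi$ also removes the continuous spectrum of the Hodge Laplacian, and this leads to our second main result.

Let $G\subset\SL_d$ be simply connected and $\Q$-isotropic, and let $\Gamma(m)<G(\Q)\cap\SL_d(\Z)$ be the principal congruence subgroup of level $m$. Suppose that $G(\R)$ has no compact factor and has \emph{deficiency one}: its absolute rank exceeds that of a maximal compact subgroup by one. Examples are $\SL_3$, $\SL_4$, and $\Spin(p,q)$ with $pq$ odd. Let $L$ be a non-zero $\Gamma(1)$-invariant lattice in a $\Q$-rational representation of $G$. We say that $L$ is \emph{strongly acyclic} if no irreducible summand of $L\otimes\mathbb C$ is isomorphic to its twist by a Cartan involution. Such lattices exist \cite[\S8.1]{BV}, and $L\oplus L^*$ is then strongly acyclic and self-dual.

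\begin{thm}\label{torsion}
Let $G$ be as above, and let $L$ be strongly acyclic and self-dual. There are an integer $a$, a group $\Gamma(2^a)\leq\Gamma\leq\Gamma(4)$ and a character $\chi\colon\Gamma\to\{\pm1\}$ for which the following hold, as $m\to\infty$ through odd integers.
\begin{enumerate}
\item Put $\Gamma_m=\Gamma\cap\Gamma(m)$. The groups $H^q(\Gamma_m,L\otimes\chi)$ are finite, and
$$\frac{1}{\vol(\Gamma_m\backslash X)}\sum_q(-1)^{q+1}\log|H^q(\Gamma_m,L\otimes\chi)|\longrightarrow t_X(L)\neq0,$$
where $t_X(L)$ is the $L^2$-torsion of $X$ per unit volume, with coefficients in $L\otimes\R$.
\item We have
$$\liminf\frac{1}{[\Gamma(1):\Gamma(2^am)]}\sum_q\log|H^q(\Gamma(2^am),L)_{\rm tors}|>0.$$
\end{enumerate}
\end{thm}

\begin{cor}\label{SL}
Let $d=3$ or $4$, and consider $\Gamma(8m)<\SL_d(\Z)$. There is $c>0$ such that the torsion subgroup of $H^*(\Gamma(8m),\Z^d)$ has order at least $\exp(c\,m^{d^2-1})$ for all large odd $m$.
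\end{cor}

For cocompact lattices, where no twist is needed, the limit formula is the theorem of Bergeron and Venkatesh \cite{BV}. In $\Q$-rank one, exponential growth was proved by Pfaff \cite{Pf} for Bianchi groups, and by M\"uller and Rochon \cite{MuR1,MuR2} for hyperbolic manifolds and for $\SL_2$ over number fields. In higher $\Q$-rank there is numerical evidence \cite{AGMY}, and Matz and M\"uller \cite{MM} found the asymptotics of a regularised analytic torsion. What has been missing there is a Cheeger--M\"uller theorem relating it to cohomology. We know of no earlier proof of exponential growth in $\Q$-rank at least two. Our argument uses the Cheeger--M\"uller theorem only on closed manifolds.

\section{Cusps and the spectrum}

\subsection{Preliminaries}\label{prelim}
Let $M=\Gamma\backslash X$ be a non-compact arithmetic manifold. Let $\g$ be the Lie algebra of $G(\R)$, and give $X$ the metric defined by the Killing form $B$. A point $x\in X$ determines a Cartan involution $\theta_x$ and a norm $|v|_x^2=-B(v,\theta_xv)$ on $\g$, with $|\Ad(g)v|_{gx}=|v|_x$. Fix a base point $o$, with stabiliser $K<G(\R)^0$ and Cartan decomposition $\g=\mathfrak k\oplus\mathfrak p$. Fix also a $\Gamma$-invariant rational lattice $\g_\Z\subset\g$ on which $B$ is integral. The letters $c,C$ denote positive constants that may change from line to line.

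Let $\widehat G$ be a central extension of $G(\R)^0$ by $\{\pm1\}$, with a splitting $\gamma\mapsto\hat\gamma$ over $\Gamma$. If $\gamma=\exp v\in\Gamma$ with $v$ nilpotent, then
$$\hat\gamma=\varepsilon(\gamma)\exp_{\widehat G}v,\qquad\varepsilon(\gamma)=\pm1.$$
The sign $\varepsilon$ is invariant under conjugation in $\Gamma$. It is a character on each $\Gamma\cap U$, because $U(\R)$ is simply connected. The splitting is \emph{cuspidal} if none of these characters is trivial.

Let $\tau$ be a finite-dimensional unitary representation of the preimage of $K$, with $\tau(-1)=-1$. It defines a bundle over $M$ with a canonical metric connection $\nabla$. Its sections are the functions on $\widehat G$ with $\psi(\hat\gamma gk)=\tau(k)^{-1}\psi(g)$. We need two cases.
\begin{itemize}
\item[(a)] $\widehat G$ is the group $\widetilde G$ of lifts of elements of $G(\R)^0$ to the spin structure of $X$. Over $K$ it is the pull-back of $\Spin(\mathfrak p)\to\SO(\mathfrak p)$. Splittings are the same as spin structures on $M$, and $\tau$ is the spinor representation. A cusp nilmanifold is Lie exactly when $\varepsilon$ is trivial on $\Gamma\cap U$.
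\item[(b)] $\widehat G=G(\R)^0\times\{\pm1\}$ and $\hat\gamma=(\gamma,\chi(\gamma))$ for a character $\chi$. Here $\varepsilon=\chi$, and we get the homogeneous bundles twisted by $\chi$.
\end{itemize}

\subsection{A height function}
We measure depth in the cusps with the $\Gamma$-invariant function
$$f(x)=\log\sum_{v\in\g_\Z}e^{-|v|_x^2}\ \geq0.$$
It plays the role of Raghunathan's exhaustion function \cite{Ra}, and satisfies uniform estimates.

\begin{lemma}\label{height}
The function $f$ has the following properties.
\begin{enumerate}
\item We have $d(x,\Gamma o)\leq C(1+f(x))$, and the set $\{f\geq s\}\subset M$ has volume at most $Ce^{-s/2}$. Moreover $M$ is covered by unit balls whose centres $x_j$ satisfy $\sum e^{-tf(x_j)}<\infty$ for all $t>0$.
\item There are finitely many maximal parabolic $\Q$-subgroups $P_i$, with nilradicals $\uu_i\subset\g$, such that for every $x\in X$ there are $i$ and $\gamma\in\Gamma$ with
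$$|\Ad(\gamma)v|_x\leq Ce^{-cf(x)}|v|_o\quad\text{for all }v\in\uu_i.$$
\item All covariant derivatives of $f$ of positive order are bounded, and $|df|\geq c$ outside a compact subset of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal $\Q$-split torus and a system of simple roots. Let $A^+$ be the set of elements $a$ in the identity component of its real points with $\alpha(a)\geq1$ for all simple roots $\alpha$. Let $a^{2\rho}$ be the product of the values at $a$ of the positive roots, with multiplicity. By reduction theory \cite[\S\S12--15]{Bo}, finitely many rational translates of a Siegel set cover $M$. In particular
$$X=\Gamma FA^+\Omega,$$
with $F\subset G(\Q)$ finite and $\Omega\subset X$ compact. The volume of a Siegel set has density $Ca^{-2\rho}\,da$ in the variable $a$.

Write $x=\gamma hay$ accordingly. Take a rational basis of $\g$ made of weight vectors, with weights $\beta_j$. For a vector $w$ with coordinates $w_j$ we have
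$$|\Ad(\gamma h)w|_x^2\asymp\sum_j\beta_j(a)^{-2}w_j^2.$$
Each lattice $\Ad(h^{-1})\g_\Z$ lies between two multiples of the lattice spanned by this basis. So for every fixed $t>0$,
\begin{equation}\label{theta}
\sum_{v\in\g_\Z}e^{-t|v|_x^2}\asymp\prod_j\max(1,\beta_j(a))=a^{2\rho}.
\end{equation}
Thus $f(x)=\log a^{2\rho}+O(1)$. Since $\log a^{2\rho}\asymp|\log a|$ on $A^+$, we get (1).

Let $\alpha$ be the simple root that is largest at $a$, and $P_\alpha$ the corresponding maximal parabolic subgroup. Every root $\beta$ in its nilradical has $\beta(a)\geq\alpha(a)\geq ce^{cf(x)}$. This gives (2), with the groups $hP_\alpha h^{-1}$.

For (3), let $\mathbb E$ be the expectation for the probability measure on $\g_\Z$ proportional to $e^{-|v|_x^2}$. By \eqref{theta} with $t=1/2$, each moment $\mathbb E|v|_x^k$ is bounded independently of $x$. Each covariant derivative of $x\mapsto|v|_x^2$ is $O(|v|_x^2)$. This bounds the derivatives of $f$.

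It remains to bound $|df|$ from below. Let $\eta>0$ be small. If $f(x)$ is large, (2) gives a maximal parabolic $\Q$-subgroup whose nilradical $\uu$ is spanned by vectors of $\g_\Z$ of norm at most $\eta$. This subgroup has a grading element $H$ with $\theta_xH=-H$, and $|H|_x$ takes finitely many values. So $\g=\bigoplus_{j\in\Z}\g_j$ orthogonally, ${\rm ad}\,H=j$ on $\g_j$, and $\uu=\bigoplus_{j>0}\g_j$. Let $v_\pm$ be the components of $v$ of positive and negative degree. Then
$$\frac{d}{dt}\Big|_{t=0}f(\exp(tH)x)=2\sum_jj\,\mathbb E|v_j|_x^2\geq2\,\mathbb E|v_+|_x^2-C\,\mathbb E|v_-|_x^2.$$
If $v_-\neq0$, then $B(v,w)$ is a non-zero integer for one of the short vectors $w\in\uu$, so $|v|_x\geq1/\eta$. Hence $\mathbb E|v_-|_x^2\leq\eta^2\,\mathbb E|v|_x^4\leq C\eta^2$.

Now pick $w\in\uu\cap\g_\Z$ with $1\leq|w|_x\leq2$. If $|v_+|_x<1/2$ then $|(v\pm w)_+|_x\geq1/2$. The parallelogram law gives
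$$e^{-|v+w|_x^2}+e^{-|v-w|_x^2}\geq2e^{-4}e^{-|v|_x^2}.$$
So $|v_+|_x\geq1/2$ with probability at least $1/(1+e^4)$. For small $\eta$ the derivative above is therefore at least a positive constant.
\end{proof}

\subsection{A Hardy inequality}
The next lemma is a version of the classical estimate for cusp forms. It will be important to know how the constant behaves in finite covers.

\begin{lemma}\label{hardy}
Fix a cuspidal splitting and a representation $\tau$. Let $k$ be odd, and let $\Gamma'<\Gamma$ be a finite index subgroup containing the $k$-th power of every unipotent element of $\Gamma$. Then every compactly supported smooth section $\psi$ over $\Gamma'\backslash X$ satisfies
$$\int e^{2cf}|\psi|^2\leq Ck^2\int\big(|\nabla\psi|^2+|\psi|^2\big).$$
Here $c$ is the constant of Lemma \ref{height}(2), and $C$ is independent of $\Gamma'$ and $k$.
\end{lemma}

\begin{proof}
Choose $v_i\in\uu_i$ with $\exp v_i\in\Gamma$ and $\varepsilon(\exp v_i)=-1$. Given $x\in X$, take $i$ and $\gamma$ from Lemma \ref{height}(2), and put $v=k\Ad(\gamma)v_i$. Then $\exp v$ lies in $\Gamma'$ and has sign $-1$, so
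$$\psi(\exp_{\widehat G}(v)g)=-\psi(g).$$
For $y\in B(x,1)$ we have $|v|_y\leq\eta(x)$, where $\eta(x)=Cke^{-cf(x)}$.

In the left-invariant metric on $\widehat G$, the squared gradient of $\psi$ is at most $u=|\nabla\psi|^2+C|\psi|^2$, where we take $C\geq1$. If $go=y$, the path $\exp(tv)g$ has constant speed $|v|_y$. Hence
$$4|\psi|^2(y)\leq\eta(x)^2\int_0^1u(\exp(tv)y)\,dt.$$
If $\eta(x)\leq1$, the isometries $\exp(tv)$ send $B(x,1)$ into $B(x,2)$, and we get
$$\eta(x)^{-2}\int_{B(x,1)}|\psi|^2\leq\int_{B(x,2)}u.$$
This is trivially true if $\eta(x)>1$. The balls here are taken in $X$.

Any non-negative $\Gamma'$-invariant function $u$ satisfies
$$\int_{\Gamma'\backslash X}\Big(\int_{B(x,r)}u\Big)dx=\vol B(o,r)\int_{\Gamma'\backslash X}u.$$
We conclude by integrating over $x$, using that $f$ is Lipschitz.
\end{proof}

\subsection{The proof of Theorem \ref{dichotomy}(1)}
We separate variables as in \cite{B}. Enlarging a parabolic subgroup shrinks its unipotent radical. So there is a maximal parabolic $\Q$-subgroup $P$, with radical $U$, such that $\varepsilon$ is trivial on $\Gamma\cap U$.

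The Langlands decomposition of $P$ gives coordinates $(u,r,z)\mapsto ua_rz$ on $X$, with $u\in U(\R)$, $r\in\R$, and $z$ in a totally geodesic subspace $X_P$. The one-parameter group $a_r$ normalises $U(\R)$, and acts by transvections along each unit speed geodesic $r\mapsto a_rz$. The level sets of $r$ are horospheres preserved by $\Gamma\cap P$.

Since $\Gamma$ is neat, $(\Gamma\cap P)/(\Gamma\cap U)$ acts freely on $X_P$. Since $\varepsilon$ is trivial on $\Gamma\cap U$, the $U(\R)$-invariant spinors form a non-zero closed subspace of the $L^2$ spinors on $(\Gamma\cap P)\backslash X$. The projection onto it is given by averaging over the compact fibres. It commutes with $D$ and preserves compactness of supports.

On this subspace, parallel transport in the $r$ direction agrees with the action of the isometry $a_r$. So the Dirac operator $A$ of the horospheres does not depend on $r$. After multiplying spinors by the square root of the volume density, the hypersurface formula reads
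$$D=J(\partial_r+A),\qquad J^2=-1,\quad JA=-AJ,$$
where $J$ is Clifford multiplication by $\partial_r$. This operator has square $-\partial_r^2+A^2$, and it anticommutes with $\psi(r)\mapsto J\psi(-r)$. Its spectrum is therefore $\{|\lambda|\geq a\}$, where $a^2$ is the bottom of the spectrum of $A^2$.

Each such $\lambda$ has compactly supported approximate eigenspinors, and these can be translated in $r$. A compact set translated far enough into the cusp embeds in $M$, by \cite[\S10]{BS}. So $\lambda$ belongs to the spectrum of $D$ on $M$. \qed

\subsection{The proof of Theorem \ref{dichotomy}(2)}
Put $\ell=e^{-cf}$. The Lichnerowicz formula and Lemma \ref{hardy} give, for $0<\eta<1$,
\begin{equation}\label{form}
D^2\geq(1-\eta)\nabla^*\nabla+c'\eta\,\ell^{-2}-C
\end{equation}
with $c'>0$. The function $\ell^{-2}$ is proper, so the spectrum is discrete by Rellich's lemma.

For Weyl's law, let $\nu(x,r)$ be the number of $\gamma\in\Gamma$ with $d(x,\gamma x)\leq r$. We claim that
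\begin{equation}\label{count}
\nu(x,r)\leq C\max(r,\ell(x))\,\nu(x,2)\quad(r\leq1),\qquad\int_M\ell(x)\nu(x,2)\,dx<\infty.
\end{equation}
There is a non-trivial unipotent $\exp v\in\Gamma$ with $|v|_x\leq C\ell(x)$. The nilpotent unit vectors form a compact set, so $d(x,\exp(tv)x)\asymp t|v|_x$ for $0\leq t|v|_x\leq1$. Hence $B(x,1)$ contains at least $c/\max(r,\ell(x))$ points of $\Gamma x$ that are $3r$-separated. This gives the first estimate.

Every point in the image of $B(x,1)$ in $M$ has at least $\nu(x,4)$ preimages in $B(x,5)$. So the integral of $\nu(\cdot,2)$ over this image is at most $\vol B(o,5)$. The second estimate now follows from Lemma \ref{height}(1).

Let $p_t$ be the scalar heat kernel of $M$. By \eqref{form} and the inequalities of Golden--Thompson and Kato,
$$t^{n/2}\Tr e^{-tD^2}\leq2^{\lfloor n/2\rfloor}e^{Ct}\int_Mt^{n/2}p_{(1-\eta)t}(x,x)\,e^{-c'\eta t/\ell(x)^2}dx.$$
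For small $t$, the Li--Yau estimate \cite{LY} gives
$$p_t(x,x)\leq C/\vol B_M(x,\sqrt t)\leq Ct^{-n/2}\nu(x,2\sqrt t).$$
By \eqref{count}, the integrand is then bounded by the integrable function $C_\eta\,\ell(x)\nu(x,2)$. We let $t\to0$ by dominated convergence, and then $\eta\to0$, to get
$$\limsup_{t\to0}t^{n/2}\Tr e^{-tD^2}\leq2^{\lfloor n/2\rfloor}(4\pi)^{-n/2}\vol(M).$$
Fatou's lemma and the local heat expansion give the opposite bound for the lower limit. Karamata's theorem concludes the proof. \qed

\section{The two spin structures}

From now on $G\subset\SL_d$ is simply connected, so that $G(\R)$ is connected. Recall that $\Gamma(m)$ is neat for $m\geq3$.

\subsection{The Lie case}
The group $\widetilde G$ of \S\ref{prelim} need not be linear: for $\SL_3$ it is the universal cover. To split it over a congruence subgroup we use the metaplectic cover \cite{Ma,Mo}.

\begin{thm}[Matsumoto, Moore]\label{meta}
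Let $H$ be a split, simply connected, almost simple $\Q$-group. The adelic group $H(\mathbb A)$ has a topological central extension by $\{\pm1\}$ that splits over $H(\Q)$ and does not split over $H(\R)$.
\end{thm}

\begin{prop}\label{Lie}
For some $m$, the manifold $\Gamma(m)\backslash X$ has a spin structure that is Lie on all cusp nilmanifolds.
\end{prop}

\begin{proof}
Let $r=\dim G\geq3$. The form $B\oplus(-B)$ is split over $\Q$, so Theorem \ref{meta} applies to $H=\Spin(B\oplus(-B))$. Let $G$ act by $\Ad$ on the first summand and trivially on the second. As $G$ is simply connected, this lifts to a $\Q$-homomorphism $G\to H$.

A maximal compact subgroup of $H(\R)$ is $(\Spin(r)\times\Spin(r))/\{\pm(1,1)\}$. Its unique non-trivial double cover is the pull-back of $\Spin(r)\to\SO(r)$ under the action on the positive definite subspace. The group $K$ acts on that subspace as the sum of $\mathfrak p$ and a trivial representation. Therefore $\widetilde G$ is the pull-back of the non-trivial double cover $\widetilde H$ of $H(\R)$.

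The adelic extension has a splitting $s_\Q$ over $H(\Q)$. It also has a splitting $s_f$ over a compact open subgroup $K_f$ of the finite adelic points, since these are totally disconnected. The image of $s_f$ commutes with the connected group $\widetilde H$. So $\gamma\mapsto s_\Q(\gamma)s_f(\gamma)^{-1}$ splits $\widetilde H$ over $H(\Q)\cap K_f$. Hence $\widetilde G$ splits over some $\Gamma(m_0)$ with $m_0\geq3$.

Let $\gamma=1+u\in\Gamma(4m_0)\cap U$. Since $4^i\binom{1/2}{i}\in\Z$, the square root $\gamma^{1/2}=\sum\binom{1/2}{i}u^i$ lies in $\Gamma(m_0)\cap U$. Thus $\varepsilon(\gamma)=\varepsilon(\gamma^{1/2})^2=1$, and we take $m=4m_0$.
\end{proof}

The proof does not need $G$ to be isotropic. So compact arithmetic manifolds are also virtually spin.

\subsection{Cuspidal characters}
Characters of compact open subgroups of $p$-adic groups that are non-trivial on all unipotent radicals are familiar from the theory of supercuspidal representations. The local part of the next proof is essentially the construction of omni-supercuspidal types of Fintzen and Shin, in the form due to Beuzart-Plessis \cite[Appendix D]{FS}. We use it at $p=2$.

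\begin{prop}\label{cuspidal}
Let $\Gamma_0<\Gamma(1)$ have finite index. There are an integer $a$, a group $\Gamma$ with $\Gamma_0\cap\Gamma(2^a)\leq\Gamma\leq\Gamma_0\cap\Gamma(4)$, and a cuspidal character $\chi\colon\Gamma\to\{\pm1\}$ that is trivial on $\Gamma_0\cap\Gamma(2^a)$.
\end{prop}

\begin{proof}
Over $\Q_2$ the group $G$ has an anisotropic maximal torus \cite[Theorem 6.21]{PR}. Let $\xi$ be a regular element of its Lie algebra. Then $\xi$ lies in no proper parabolic subalgebra defined over $\Q_2$. Otherwise it would lie in a Levi subalgebra, and its centraliser would contain a split torus.

A parabolic subalgebra is the orthogonal complement of its nilradical. So the linear form $\varphi=B(\xi,\cdot)$ is non-zero on the nilradical $\uu$ of every proper parabolic $\Q_2$-subalgebra. Extend $\varphi$ to the matrix algebra $M_d(\Q_2)$, and rescale it to be integral on $M_d(\Z_2)$. The nilradicals form a compact set, and the ideal $\varphi(\uu\cap M_d(\Z_2))$ is a locally constant function of $\uu$. So there is $e\geq1$ such that none of these ideals is contained in $2^e\Z_2$.

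For $j>e$, the formula
$$\lambda(1+2^jA)=\varphi(A)\bmod2^e$$
defines a homomorphism $\lambda\colon\Gamma_0\cap\Gamma(2^j)\to\Z/2^e\Z$. Choose $j>e$ and an odd $k$ such that $\gamma^{2^{j-2}k}\in\Gamma_0$ for all $\gamma\in\Gamma(1)$. Let $b$ be the odd part of $d!$.

Let $U$ be the unipotent radical of a proper parabolic $\Q$-subgroup. Its Lie algebra contains an integer matrix $v$ with $\varphi(v)\not\equiv0\bmod2^e$. The matrix $\exp(4bv)$ is integral, so $\gamma=\exp(2^jkbv)$ lies in $\Gamma_0\cap U$. Moreover $\gamma\equiv1+2^jkbv\bmod2^{2j-1}$, so $\lambda(\gamma)=kb\,\varphi(v)\neq0$.

Every non-zero subgroup of $\Z/2^e\Z$ contains the unique element of order two. So we may take $\Gamma=\lambda^{-1}\{0,2^{e-1}\}$, with $\chi$ the restriction of $\lambda$, and $a=j+e$.
\end{proof}

\begin{example}\label{exSL}
For $G=\SL_d$ we may take $\Gamma=\Gamma(4)$, $a=3$, and
$$\chi(1+4A)=(-1)^{{\rm tr}(\xi A)},$$
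where $\xi$ is an integer matrix whose characteristic polynomial is irreducible modulo $2$. Indeed, each $U$ contains all the matrices $1+4A$ with $A\in{\rm Hom}(\Z^d/W,W)$, for some proper primitive sublattice $W\neq0$. One of these has ${\rm tr}(\xi A)$ odd, because $\xi$ does not preserve $W/2W$.
\end{example}

\subsection{The proof of Theorem \ref{existence}}
By Proposition \ref{Lie}, the given manifold has a finite cover $\Gamma_0\backslash X$ with a spin structure that is Lie on all cusp nilmanifolds. Take $\Gamma$ and $\chi$ from Proposition \ref{cuspidal}. The lifted spin structure on $\Gamma\backslash X$ is still Lie everywhere. Multiplying the splitting by $\chi$ gives a second spin structure with $\varepsilon=\chi$, which is non-Lie everywhere. \qed

Corollary \ref{dirac} follows from Theorems \ref{dichotomy} and \ref{existence}. For the equivalence between bounding on all cusps and having a spinnable Dehn filling, see \cite[\S2.1]{MR}.

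\section{Torsion growth}

Let $G$ and $L$ be as in Theorem \ref{torsion}. Deficiency one implies that $n$ is odd. Take $a$, $\Gamma$ and $\chi$ as in Proposition \ref{cuspidal} with $\Gamma_0=\Gamma(1)$. For odd $m$ we write
$$M_m=\Gamma_m\backslash X,\qquad v_m=\vol(M_m),\qquad E=L\otimes\chi.$$
Let $b$ again be the odd part of $d!$. Then $m$ divides $\binom{bm}{i}$ for $0<i<d$. So $\Gamma_m$ contains the $bm$-th power of every unipotent element of $\Gamma$, and Lemma \ref{hardy} applies to $M_m$ with $k=bm$.

We will truncate $M_m$ and double it. The double has small eigenvalues, which could a priori dominate its analytic torsion. We control them by varying the height of truncation: moderate heights show that they are few, and large heights show that none is smaller than a negative power of $m$. The last step is where $\chi$ is used. Truncation arguments for $L^2$-torsion go back to L\"uck and Schick \cite{LS}.

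\subsection{Analytic torsion}\label{facts}
We give the flat bundle $E_\R$ its standard metric, as in \cite[\S3]{BV}. Forms with values in $E_\R$ are then sections of a bundle of type (b) in \S\ref{prelim}. Let $\Delta$ be the Hodge Laplacian on these forms.

On any complete manifold carrying a flat bundle with a metric, let $h(t,x)$ be the pointwise trace at $(x,x)$ of the kernel of $\frac12\sum_q(-1)^qq\,e^{-t\Delta_q}$. For $T\geq1$ put
$$I_T(x)=\frac{d}{dz}\Big|_{z=0}\frac{1}{\varGamma(z)}\int_0^Tt^{z-1}h(t,x)\,dt,\qquad J_T(x)=\int_T^\infty h(t,x)\frac{dt}{t}.$$
Here $\varGamma$ is Euler's function, and $I_T$ is defined by meromorphic continuation. We will use four known results.

\begin{itemize}
\item[(A)] \emph{Spectral gap} \cite[Lemma 4.1 and its proof]{BV}. There is $\delta>0$ such that Kuga's Laplacian on $(\pi\otimes\Lambda^*\mathfrak p^*\otimes L)^K$ is at least $\delta$, for every irreducible unitary representation $\pi$ of $G(\R)$. By direct integral decomposition, $\Delta\geq\delta$ on compactly supported forms on $X$ and on every $M_m$, with or without the twist by $\chi$.
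\item[(B)] \emph{$L^2$-torsion} \cite[Proposition 5.2]{BV}. On $X$, the constant $t_X(L)=I_T+J_T$ is non-zero. Indeed each irreducible summand contributes with the same sign.
\item[(C)] \emph{The Cheeger--M\"uller theorem} \cite{Mu}, see also \cite[\S\S2,4]{BV}. Let $Y$ be a closed oriented manifold of odd dimension, and $E$ a local system of lattices with $H^*(Y,E_\R)=0$. Then, for any metrics on $Y$ and $E_\R$,
$$\int_Y(I_T+J_T)=\sum_q(-1)^{q+1}\log|H^q(Y,E)|.$$
\item[(D)] \emph{Locality} \cite{CGT}, see also \cite[\S2]{LS}. Say that a family of complete manifolds with flat bundles has \emph{bounded curvature} if the curvature tensor, and the derivative of the bundle metric under the flat connection, are uniformly bounded together with each of their derivatives. Suppose also that the injectivity radii are bounded below. Then the heat kernels have uniform small-time expansions on the diagonal, and are uniformly bounded for $t$ in a compact subset of $(0,\infty)$. Their traces at two points with isomorphic $R$-balls, $R\geq1$, differ by at most $C_Te^{-cR^2/t}$ for $t\leq T$. Consequently $|I_T|\leq C_T$, and the values of $I_T$ at two such points differ by at most a number $\epsilon(T,R)$ that tends to $0$ as $R\to\infty$.
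\end{itemize}

\subsection{The doubling trick}
Fix $s_0\geq1$ such that $|df|\geq c$ on $\{f\geq s_0-2\}$. On this set the vector field ${\rm grad}f/|df|^2$ is bounded, with all its derivatives, by Lemma \ref{height}(3).

Let $s\geq s_0$. The flow retracts $M_m$ onto the compact manifold $M_{m,s}=\{f\leq s\}$. It also identifies $\{|f-s|\leq2\}$ with $Z\times[-2,2]$, where $Z=\partial M_{m,s}$. Flat parallel transport identifies $E_\R$ there with the pull-back of its restriction to $Z$.

Using a fixed cut-off function of $f-s$, we change the metrics of $M_{m,s}$ and $E_\R$ on $Z\times[-2,0]$ so that they become products on $Z\times[-1,0]$. Let $Y_{m,s}$ be the double of the result. It is a closed oriented Riemannian manifold, and we pull back $E$ and $f$ to it by the folding map.

\begin{lemma}\label{geometry}
The following hold, with constants independent of $m$ and $s$.
\begin{enumerate}
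\item The family $Y_{m,s}$ has bounded curvature. The set $\{f\geq r\}\subset Y_{m,s}$ has volume at most $Ce^{-r/2}v_m$.
\item There is $\kappa>0$ such that, if $s\leq\kappa\log m$, the injectivity radius of $Y_{m,s}$ is at least $c$, and that of $M_m$ is at least $\kappa\log m$ at all points of $M_{m,s}$.
\item For $s\leq s'$ there is a diffeomorphism $Y_{m,s}\to Y_{m,s'}$, covered by an isomorphism of flat bundles, that distorts both metrics by a factor at most $e^{Cs'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{height}(1) and (3).

A non-trivial element of $\Gamma(m)$ has an entry of size at least $m-1$, so it moves $o$ by at least $c\log m-C$. By normality the same holds at every point of $\Gamma o$. By Lemma \ref{height}(1), it moves every point of $\{f\leq s\}\subset X$ by at least $c\log m-Cs$. The double of $\{f\leq s\}\subset X$ has injectivity radius bounded below, by Lemma \ref{height}(3) and the implicit function theorem. Its folding map to $X$ is uniformly Lipschitz, and its quotient by $\Gamma_m$ is $Y_{m,s}$. This proves (2) for small $\kappa$.

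For (3), stretch $\{s-2\leq f\leq s\}$ onto $\{s-2\leq f\leq s'\}$ along the flow lines, by a map that is a translation near each end, and then double. By Gr\"onwall's inequality, the flow and the flat parallel transport distort norms by at most $e^{Cs'}$ in time at most $s'$.
\end{proof}

\subsection{Small eigenvalues}
Let $N_{m,s}(\lambda)$ be the number of eigenvalues of $\Delta$ on $Y_{m,s}$ that lie in $[0,\lambda)$, counted in all degrees and with multiplicity.

\begin{prop}\label{small}
There is a constant $C_0$ such that:
\begin{enumerate}
\item $N_{m,s}(\lambda)\leq N_{m,s'}(e^{C_0s'}\lambda)$ if $s\leq s'$;
\item $N_{m,s}(\delta/2)\leq C_0e^{-s/2}v_m$ if $s\leq\kappa\log m$;
\item $N_{m,s}(\delta/2)=0$ if $s\geq C_0\log2m$.
\end{enumerate}
Only (3) requires $\chi$ to be cuspidal.
\end{prop}

\begin{proof}
The multiplicity of $0$ is a topological invariant. The positive eigenvalues are, each repeated twice, the min-max values of the ratio
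$$\|\omega\|^2\big/\inf\{\|\sigma\|^2:d\sigma=\omega\}$$
on exact forms $\omega$. This ratio involves no derivatives of the metrics, so (1) follows from Lemma \ref{geometry}(3). The argument is Dodziuk's \cite{Do}.

Choose smooth functions $\phi_1,\phi_2$ of $f-s$ with $\phi_1^2+\phi_2^2=1$, such that $\phi_1$ is supported in $\{f<s-2\}$ and $\phi_2$ in $W=\{f>s-w\}$. If the constant $w$ is large enough, we can arrange that $|d\phi_1|^2+|d\phi_2|^2\leq\delta/2$. We have the localisation formula
$$\langle\Delta\psi,\psi\rangle=\sum_i\langle\Delta(\phi_i\psi),\phi_i\psi\rangle-\int\big(|d\phi_1|^2+|d\phi_2|^2\big)|\psi|^2.$$
The metrics are unchanged on the support of $\phi_1$, so (A) applies to $\phi_1\psi$. If $\psi\neq0$ is a combination of eigenforms with eigenvalues below $\delta/2$, we deduce that
$$\langle\Delta(\phi_2\psi),\phi_2\psi\rangle<\delta\|\phi_2\psi\|^2.$$
In particular $\phi_2\psi\neq0$. So there is a space $\mathcal V$ of forms supported in $W$, of dimension $N_{m,s}(\delta/2)$, on which the Rayleigh quotient is less than $\delta$.

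Suppose that $s\leq\kappa\log m$. By Jensen's inequality, every unit vector $\psi\in\mathcal V$ has $\langle e^{-\Delta}\psi,\psi\rangle\geq e^{-\delta}$. Hence $e^{-\delta}\dim\mathcal V$ is at most the integral over $W$ of the pointwise trace of $e^{-\Delta}$. By Lemma \ref{geometry} and (D), this is at most $C\vol(W)\leq Ce^{-s/2}v_m$. This proves (2).

For (3), cover $W$ by its two open halves and the collar $Z\times(-1,1)$. Each of these three sets is identified with an open subset of $\{f>s-w\}\subset M_m$. By Lemma \ref{height}(3), the identifications change $L^2$ and $H^1$ norms by bounded factors. We use a partition of unity depending only on the collar coordinate, and apply Lemma \ref{hardy} to each piece. For $\psi$ supported in $W$ this gives
$$e^{2c(s-w)}\|\psi\|^2\leq Cm^2\|\psi\|_{H^1}^2\leq Cm^2\big(\langle\Delta\psi,\psi\rangle+\|\psi\|^2\big).$$
The second inequality comes from the Weitzenb\"ock formula. It needs bounded curvature, but no bound on the injectivity radius. If $\mathcal V\neq0$ we get $e^{2c(s-w)}\leq Cm^2(1+\delta)$, which is false for $s\geq C_0\log2m$ with $C_0$ large.
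\end{proof}

\begin{cor}\label{integral}
If $s_0\leq s\leq\kappa\log m$, then
$$\int_0^{\delta/2}N_{m,s}(\lambda)\frac{d\lambda}{\lambda}\leq Cv_m\big(se^{-s/2}+m^{-\kappa/2}\log m\big).$$
\end{cor}

\begin{proof}
The integral equals $C_0\int_0^\infty g(r)\,dr$, where $g(r)=N_{m,s}(e^{-C_0r}\delta/2)$ is non-increasing. For $r\leq s$ we have $g(r)\leq C_0e^{-s/2}v_m$. For $r\geq s$ we have $g(r)\leq N_{m,r}(\delta/2)$. Therefore $g(r)\leq C_0e^{-r/2}v_m$ for $s\leq r\leq\kappa\log m$. By monotonicity $g(r)\leq C_0m^{-\kappa/2}v_m$ for all larger $r$. Finally $g(r)=0$ for $r\geq\max(s,C_0\log2m)$.
\end{proof}

\subsection{The proof of Theorem \ref{torsion}(1)}
The double retracts onto either half. By excision and Lefschetz duality,
\begin{equation}\label{split}
H^q(Y_{m,s},E)\cong H^q(\Gamma_m,E)\oplus H_{n-q}(\Gamma_m,E).
\end{equation}
Taking $s$ large, Proposition \ref{small}(3) shows that these groups are finite. As $E$ is self-dual, the last summand has the same order as $H^{n+1-q}(\Gamma_m,E)$. Let $S_m$ be the alternating sum in the statement. Since $n+1$ is even, (C) gives
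$$2S_m=\int_{Y_{m,s}}(I_T+J_T)$$
for all $s\geq s_0$ and $T\geq1$. We fix $s$, $T$ and $R\geq1$, and let $m$ be large. As in \cite{BV}, we treat small and large times separately.

By Lemma \ref{geometry}(2), the $R$-ball around any point of $Y_{m,s}$ with $f<s-2-CR$ is isomorphic to a ball in $X$, together with its bundle. The remaining points have volume at most $C_Re^{-s/2}v_m$, both in $Y_{m,s}$ and in $M_m$. On $X$ we have $|J_T|\leq Ce^{-\delta T}$ by (A). So (D) gives
$$\Big|\frac{1}{2v_m}\int_{Y_{m,s}}I_T-t_X(L)\Big|\leq\epsilon(T,R)+C_{T,R}\,e^{-s/2}+Ce^{-\delta T}.$$

The integral of $J_T$ is at most $n\sum_\lambda\int_T^\infty e^{-\lambda t}\,dt/t$ in absolute value, where $\lambda$ runs over the eigenvalues on $Y_{m,s}$. A term with $\lambda\geq\delta/2$ is at most $Ce^{-\delta T/2}e^{-\lambda}$, and $\Tr e^{-\Delta}\leq Cv_m$ by (D). A term with $\lambda<\delta/2$ is at most $C+\log(\delta/2\lambda)$. The sum of these logarithms is the integral in Corollary \ref{integral}. Using also Proposition \ref{small}(2), we get
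$$\Big|\frac{1}{2v_m}\int_{Y_{m,s}}J_T\Big|\leq C\big(e^{-\delta T/2}+se^{-s/2}+m^{-\kappa/2}\log m\big).$$

Combining the two estimates,
$$\limsup_{m\to\infty}\Big|\frac{S_m}{v_m}-t_X(L)\Big|\leq\epsilon(T,R)+C_{T,R}\,se^{-s/2}+Ce^{-\delta T/2}.$$
The left side does not depend on $s$, $R$ or $T$. Letting these tend to infinity, in this order, shows that it is zero. By (B) the limit $t_X(L)$ is non-zero. \qed

\subsection{The proof of Theorem \ref{torsion}(2)}
Put $\Gamma'=\Gamma(2^am)$. Let $\beta_m$ be the rank of $H^*(\Gamma',L)$, and $\sigma_m$ the logarithm of the order of its torsion subgroup.

Apply Proposition \ref{small}(2) to the group $\Gamma(2^a)$ with the trivial character, at height $s=\kappa\log m$. By \eqref{split}, this shows that $\beta_m=o(v_m)$.

The order of $Q=\Gamma_m/\Gamma'$ is bounded independently of $m$, and $\chi$ is trivial on $\Gamma'$. Consider the Hochschild--Serre spectral sequence
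$$H^i(Q,A_j)\Rightarrow H^{i+j}(\Gamma_m,E),\qquad A_j=H^j(\Gamma',L)\otimes\chi.$$
The abutment is finite. So the limit terms with $i=0$ are finite subgroups of the $A_j$, and have order at most $e^{\sigma_m}$. For $0<i\leq n$, the group $H^i(Q,A_j)$ is killed by $|Q|$ and is a subquotient of a sum of $|Q|^i$ copies of $A_j$. Each $A_j$ is generated by at most $\beta_m+\sigma_m/\log2$ elements. It follows that
$$|S_m|\leq\sum_q\log|H^q(\Gamma_m,E)|\leq C(\sigma_m+\beta_m).$$
By part (1), $\sigma_m\geq cv_m$ for large $m$. Finally $v_m\asymp[\Gamma(1):\Gamma']$. \qed

\begin{proof}[Proof of Corollary \ref{SL}]
The Cartan involution of $\SL_d(\R)$ exchanges the standard representation and its dual, and these are not isomorphic for $d\geq3$. So Theorem \ref{torsion} applies to $L=\Z^d\oplus(\Z^d)^*$, and we may take $a=3$ by Example \ref{exSL}. The inverse transpose preserves $\Gamma(8m)$, so the two summands of $L$ have isomorphic cohomology. The index of $\Gamma(8m)$ is comparable to $m^{d^2-1}$.
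\end{proof}

\section{Final remarks and questions}

Proposition \ref{cuspidal} uses arithmeticity in an essential way: each cusp group must be dense in an open subgroup of the $2$-adic points of the unipotent radical. Our argument says nothing about other lattices.

\medskip
\noindent{\bf Question 1:} {\em Does every non-arithmetic cusped real or complex hyperbolic manifold have a finite cover with a spin structure whose Dirac spectrum is discrete?}
\medskip

Theorem \ref{torsion} gives the exact growth rate only for the twisted coefficients $L\otimes\chi$. For $L$ itself it gives a positive lower bound. It does not address trivial coefficients, for which the gap (A) fails.

\medskip
\noindent{\bf Question 2:} {\em Does the limit formula of Theorem \ref{torsion}(1) hold for the torsion subgroups of $H^q(\Gamma(m),L)$, with no twist and no restriction on $m$?}

\end{document}
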